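\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\HH}{\mathcal H^1_L}
\newcommand{\Lo}{L^2_\circ}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\ran}{\operatorname{ran}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Hardy spaces without doubling or Gaussian estimates]{Hardy spaces and Riesz transforms associated to non-negative self-adjoint operators without doubling or Gaussian estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We define a Hardy space $\HH$, and a local version of it, for every non-negative self-adjoint operator $L$ whose semigroup is dominated by a symmetric sub-Markovian one. No metric, doubling condition or heat kernel bound is involved. Riesz transforms, imaginary powers and the Poisson maximal operator map $\HH$ into $L^1$, interpolation with $L^2$ gives back $L^q$, and $\HH$ is the usual Hardy space when Gaussian estimates hold. Our main result extends the Burkholder--Gundy--Silverstein inequality to every stochastically complete weighted Riemannian manifold: $\|\nabla L^{-1/2}f\|_p\le C_p\|f^*\|_p$ for all $0<p<2$, where $f^*$ is the Brownian maximal function and $C_p$ depends only on $p$. Smooth magnetic and non-negative electric potentials are allowed.
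\end{abstract}

\maketitle

\section{Introduction}

The real variable theory of Hardy spaces grew out of a theorem of Burkholder, Gundy and Silverstein \cite{BGS}. They showed that, for every $p>0$, the conjugate of a harmonic function is controlled in $L^p$ by its maximal function, taken along Brownian paths or over non-tangential regions. Fefferman and Stein \cite{FS} developed the theory in $\mathbb R^n$, with Riesz transforms in the role of the conjugate function. Coifman \cite{Co} passed from maximal functions to atoms, and Goldberg \cite{Go} introduced the local spaces $h^p$.

Hardy spaces $H^p_L$ adapted to an operator $L$ are studied in \cite{AMR}, \cite{DY}, \cite{HLMMY} and \cite{SY}, among many other papers. Local versions appear in \cite{CMM} and, with variable exponents, in the work of Almeida, Betancor, Dalmasso and Rodr\'iguez-Mesa \cite{ABDR}, which was our starting point. All these theories are built on balls and need a measure that is doubling, at least at small scales. To recover $L^q$ for every $1<q<2$ by interpolation, one also assumes Gaussian or similar bounds for the heat kernel.

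When these hypotheses fail, Hardy spaces have been constructed for one geometry at a time. Examples are manifolds with bounded geometry and a spectral gap (\cite{MaMV}, \cite{MMV}), the Gauss measure (\cite{Po}) and, very recently, Laplacians with drift (\cite{BuLy}), Damek--Ricci spaces (\cite{BeLi}) and manifolds with ends (\cite{CLY}). Probabilistic Hardy spaces make sense for any diffusion (\cite{Va}). However, the martingale approach to Riesz transforms (\cite{Ba}, \cite{GV}) commutes the gradient with the semigroup, and this requires a lower bound for the curvature.

For weak type estimates the situation changed in 2026. Ouyang, Spector and Stockdale \cite{OSS} replaced the Calder\'on--Zygmund decomposition by the solution of an obstacle problem, and obtained a dimension-free weak type $(1,1)$ bound for the Riesz transform in $\mathbb R^n$. With this method Chen, Jiang, B.~Li and H.-Q.~Li proved the weak type $(1,1)$ on every complete non-compact manifold (see \cite[Section 12]{CLY}), removing the hypotheses of Coulhon and Duong \cite{CD}. Ouhabaz \cite{Ou} treated elliptic and magnetic Schr\"odinger operators. Those estimates depend only on the size of $f$, while Hardy space estimates depend on its cancellation.

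The purpose of this paper is to obtain Hardy space estimates in a comparable generality. We first fix the setting. Let $(X,\mu)$ be a $\sigma$-finite measure space. We assume that
\begin{enumerate}[label=(A\arabic*)]
\item $L$ is a non-negative self-adjoint operator in $L^2(X)$;
\item there is a non-negative self-adjoint operator $\mathcal L$ such that $\{e^{-t\mathcal L}\}_{t>0}$ is sub-Markovian and $|e^{-tL}f|\le e^{-t\mathcal L}|f|$ for $f\in L^2(X)$ and $t>0$.
\end{enumerate}
We write $A=L^{1/2}$, $P_t=e^{-tA}$ and $Q_t=e^{-t\mathcal L^{1/2}}$. The closure of $\ran A$ in $L^2(X)$ is denoted by $\Lo$. It is the whole of $L^2(X)$ when $L$ is injective.

A \emph{gradient} for $L$ is a linear map $\mathsf D$ from $\Dom A$ into vector valued functions such that $\|\mathsf Dg\|_2\le\|Ag\|_2$ and $\mathsf Dg=0$ almost everywhere on $\{g=0\}$. The associated Riesz transform is the contraction $R$ on $\Lo$ determined by $R(Ag)=\mathsf Dg$. The following operators satisfy (A1) and (A2), and their usual gradients have these two properties:
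\begin{enumerate}[label=(\roman*)]
\item the Laplacian of an arbitrary weighted Riemannian manifold;
\item real symmetric elliptic operators with measurable coefficients and Dirichlet or Neumann conditions on an arbitrary open set;
\item magnetic Schr\"odinger operators $(\nabla+i\alpha)^*(\nabla+i\alpha)+V$, with $\alpha\in L^2_{\rm loc}$ real and $0\le V\in L^1_{\rm loc}$, for which $\mathsf D=(\nabla+i\alpha,V^{1/2})$;
\item the Ornstein--Uhlenbeck operator, in finite or infinite dimension.
\end{enumerate}

We say that $a$ is an \emph{atom} when there are a measurable set $\Omega$, with $0<\mu(\Omega)<\infty$, and $w\in\Dom A$ such that
\[
a=Aw,\qquad w=0\ \text{ outside }\Omega,\qquad \|a\|_2\le\mu(\Omega)^{-1/2}.
\]
This resembles the atoms $L^Mb$ of \cite{HLMMY}, but the power of $L$ is $1/2$ and $\Omega$ is an arbitrary set. We will see that $\|a\|_1\le2$. The Hardy space $\HH$ consists of the sums $f=\sum_j\lambda_ja_j$, where the $a_j$ are atoms and $\sum_j|\lambda_j|<\infty$. Its norm is the infimum of $\sum_j|\lambda_j|$. It is a Banach space, continuously contained in $L^1(X)$. We define the local Hardy space as $\mathcal H^1_{L+I}$.

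Our first result shows that $\HH$ is an endpoint for the $L^q$ scale.

\begin{thm}\label{thm1}
Assume \emph{(A1)} and \emph{(A2)}.
\begin{enumerate}[label=(\roman*)]
\item Let $T$ be a Riesz transform, the maximal operator $\sup_{t>0}|P_tf|$, the square function $(\int_0^\infty|tAP_tf|^2\frac{dt}t)^{1/2}$, or a multiplier $m(L)$, where $m$ is holomorphic and $|m|\le1$ in $\{|\arg z|<\vartheta\}$ for some $\vartheta\in(\pi/2,\pi)$. Then
\[
\|Tf\|_1\le C\|f\|_{\HH},\quad f\in\Lo\cap\HH .
\]
The constant is absolute, except that in the last case it depends on $\vartheta$.
\item Let $T$ be a sublinear operator such that $\|Tf\|_2\le\|f\|_2$ for $f\in\Lo$ and $\|Ta\|_1\le1$ for every atom $a$. Then, for $1<q<2$,
\[
\|Tf\|_q\le C_q\|f\|_q,\quad f\in\Lo\cap L^q(X),
\]
where $C_q$ depends only on $q$.
\end{enumerate}
\end{thm}

In the Gaussian setting we recover the known spaces. If $X$ carries a metric $d$, put
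\[
S_Lf(x)=\left(\int_0^\infty\int_{B(x,t)}|t^2Le^{-t^2L}f(y)|^2\frac{d\mu(y)\,dt}{t\,\mu(B(x,t))}\right)^{1/2}.
\]
The space $H^1_L$ is the completion of $\{f\in L^2(X):S_Lf\in L^1(X)\}$ for the norm $\|S_Lf\|_1$.

\begin{thm}\label{thm2}
Let $(X,d,\mu)$ be a doubling metric measure space with $\mu(X)=\infty$. Assume \emph{(A1)}, \emph{(A2)}, and that the kernel of $e^{-tL}$ is bounded in modulus by $C\mu(B(x,\sqrt t))^{-1}e^{-c\,d(x,y)^2/t}$. Then $\HH=H^1_L$ with equivalent norms.
\end{thm}

For such an operator on $\mathbb R^n$, \cite[Theorem 1.4]{ABDR} with $p(\cdot)\equiv1$ then shows that $\mathcal H^1_{L+I}$ is the local Hardy space $h^1_L$ of that paper.

We come to the main result, in which the hypothesis is a maximal function estimate. Let $M$ be a connected Riemannian manifold without boundary, of any dimension, and let $\mu$ be a measure with a smooth positive density. Let $\mathcal L$ be the Friedrichs extension of the weighted Laplacian $-\Delta_\mu$. We assume that $M$ is stochastically complete, that is, $e^{-t\mathcal L}1=1$. Given a smooth real $1$-form $\alpha$ and a smooth function $V\ge0$, let $\nabla_\alpha=\nabla+i\alpha$ and let $L$ be the Friedrichs extension of $\nabla_\alpha^*\nabla_\alpha+V$. The basic cases are $\alpha=0$ with $V=0$, and $\alpha=0$ with $V=1$, which gives the local theory.

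Let $Z_s=(x_s,y_s)$ be the diffusion in $M\times(0,\infty)$ generated by $\Delta_\mu+\partial_y^2$, and let $\tau$ be the time at which it reaches $y=0$. We denote by $\PP_z$ its law when it starts at $z$, and put $\PP_y=\int_M\PP_{(x,y)}\,d\mu(x)$. For $f\in L^2(M)$ we write $u(x,y)=P_yf(x)$ and define
\[
f^*=\sup_{0\le s<\tau}|u(Z_s)|,\qquad \|f^*\|_p^p=\sup_{y>0}\E_y[(f^*)^p].
\]
For the Laplacian in $\mathbb R^n$, $\|f^*\|_p$ is equivalent to the classical $H^p$ quasi-norm (\cite{BG}, \cite{BGS}).

\begin{thm}\label{thm3}
Let $M$ and $L$ be as above, and let $f\in\Lo$.
\begin{enumerate}[label=(\roman*)]
\item For every $0<p<2$,
\[
\|\nabla_\alpha L^{-1/2}f\|_p+\|V^{1/2}L^{-1/2}f\|_p\le C_p\|f^*\|_p,
\]
where $C_p$ depends only on $p$.
\item If $\|f^*\|_1<\infty$, then $f\in\HH$ and $\|f\|_{\HH}\le C\|f^*\|_1$, with an absolute constant.
\end{enumerate}
\end{thm}

For $p>1$, Doob's inequality turns (i) into the $L^p$ bound that follows from the weak type theorems quoted above. The new range is $0<p\le1$. Part (ii) is the counterpart of Coifman's theorem, and its proof gives a decomposition into bounded atoms for $p<1$ as well.

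The theorem has a purely analytic form. For every $z=(x,y)$ choose an open set $B_z\subset M$ with $Q_y\chi_{B_z}(x)\ge1/2$. A large enough ball centered at $x$ will do. Define the non-tangential maximal function
\[
Nf(x')=\sup\{|u(z)|:x'\in B_z\},\quad x'\in M.
\]

\begin{cor}\label{cor4}
Theorem \ref{thm3} holds with $\|Nf\|_p$ in place of $\|f^*\|_p$, for every choice of the sets $B_z$.
\end{cor}

The radial maximal function $\sup_y|P_yf|$ cannot be used here (Remark \ref{radial}). We do not claim a converse of Theorem \ref{thm3}(ii) in general, and we do not consider variable exponents.

The decomposition in Lemma \ref{balayage} is a version of the one in \cite{OSS}, and the derivation of weak type estimates from it is also due to those authors. Our starting observation is that the exceptional set of this decomposition has nearly minimal measure among all competitors (Lemma \ref{minimal}). Hence it is small whenever $f$ has cancellation, although its definition makes no reference to cancellation. To prove Theorem \ref{thm3} we construct a competitor by cutting off $u$ in the formula $L^{-1/2}f=\int_0^\infty u(\cdot,y)\,dy$. Cutting off $u$ near the region where it is large goes back to \cite{FS}. Here the cut-off is a Feynman--Kac functional, and no derivative is ever commuted with the semigroup.

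Section 2 contains the decomposition and its properties. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 3 and 4. Section 5 is devoted to Theorem \ref{thm3} and Corollary \ref{cor4}. The letter $C$ stands for a positive constant, not always the same. Outside Section 4 it is absolute unless a dependence is indicated.

\section{Kato inequalities and partial balayage}

In this section we assume only (A1) and (A2). We have the subordination formula
\begin{equation}\label{sub}
P_t=\frac t{2\sqrt\pi}\int_0^\infty e^{-t^2/4s}e^{-sL}\frac{ds}{s^{3/2}},
\end{equation}
and the same formula relates $Q_t$ to $\mathcal L$. Hence $|P_tf|\le Q_t|f|$. Both semigroups are contractive on every $L^p(X)$, $1\le p\le\infty$, and strongly continuous when $p<\infty$. By \eqref{sub}, for $F\ge0$,
\begin{equation}\label{mono}
Q_tF\le\frac ts\,Q_sF,\quad 0<s<t .
\end{equation}
Therefore $Q_tF\le\frac2t\int_0^tQ_sF\,ds$. The Hopf--Dunford--Schwartz ergodic theorem (\cite[VIII.7]{DS}) implies that $F\mapsto\sup_tQ_t|F|$ is of weak type $(1,1)$ and bounded on $L^2(X)$, with absolute constants.

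If $v\in L^2(X)$ and $F\in L^1(X)+L^2(X)$, we write $Av=F$ when
\[
v-P_tv=\int_0^tP_sF\,ds,\quad t>0.
\]
For $v\in\Dom A$ this is the usual meaning. The next lemma is a standard form of Kato's inequality.

\begin{lem}\label{kato}
Let $j(z)=J(|z|)$, where $J$ is convex and non-decreasing and $J(0)=0$. Suppose that $Av=F$, that $j(v)\in L^1(X)$, and that $\eta\in L^2(X)$ is almost everywhere a subgradient of $j$ at $v$. If $F\in L^2(X)$ or $\eta$ is bounded, then $\Re\langle F,\eta\rangle\ge0$.
\end{lem}

\begin{proof}
By Jensen's inequality, $j(P_tv)\le J(Q_t|v|)\le Q_tj(v)$. Thus
\[
\Re\langle v-P_tv,\eta\rangle\ge\int_Xj(v)\,d\mu-\int_Xj(P_tv)\,d\mu\ge0 .
\]
Divide by $t$ and let $t\to0$.
\end{proof}

\begin{lem}\label{tails}
Suppose that $w\in\Dom A$ vanishes outside a set $\Omega$ of finite measure, and put
\[
\mathcal Tw=\frac1{2\sqrt\pi}\int_0^\infty e^{-s\mathcal L}|w|\frac{ds}{s^{3/2}} .
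\]
Then
\[
\int_{X\setminus\Omega}|Aw|\,d\mu\le\int_{X\setminus\Omega}\mathcal Tw\,d\mu\le\int_\Omega|Aw|\,d\mu .
\]
In particular, every atom satisfies $\|a\|_1\le2$.
\end{lem}

\begin{proof}
By \eqref{sub}, $t^{-1}Q_t|w|$ increases to $\mathcal Tw$ as $t\to0$. Outside $\Omega$ we have $|w-P_tw|\le Q_t|w|$, which gives the first inequality. Since $w\in L^1(X)$,
\[
\int_{X\setminus\Omega}Q_t|w|\,d\mu\le\int_\Omega(|w|-Q_t|w|)\,d\mu\le\int_\Omega|w-P_tw|\,d\mu .
\]
The second inequality follows on dividing by $t$ and letting $t\to0$.
\end{proof}

\begin{lem}\label{balayage}
Let $f=Ag$, with $g\in\Dom A$, and let $\lambda>0$. There exists $w\in\Dom A\cap L^1(X)$ such that $h=f-Aw$ satisfies
\[
|h|\le\lambda,\qquad h=\lambda\frac w{|w|}\ \text{ on }\{w\ne0\}.
\]
Moreover, $\|w\|_2\le7\|g\|_2$ and $\|h\|_2^2\le\Re\langle f,h\rangle$.
\end{lem}

\begin{proof}
Regard $L^2(X)$ as a real Hilbert space and let $\Phi(w)=\lambda\|w\|_1$. The conditions on $h$ say that $h\in\partial\Phi(w)$. Since $\Phi((I+tA)^{-1}w)\le\Phi(w)$ for all $t>0$, the operator $A+\partial\Phi$ is maximal monotone (\cite[Proposition 2.17]{Br}). So for $\varepsilon>0$ there are $w_\varepsilon\in\Dom A$ and $h_\varepsilon\in\partial\Phi(w_\varepsilon)$ with
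\[
(A+\varepsilon)w_\varepsilon+h_\varepsilon=f+\varepsilon g .
\]
The function $v=g-w_\varepsilon$ satisfies $(A+\varepsilon)v=h_\varepsilon$. Lemma \ref{kato} with $\eta=v\min\{|v|,K\}$ gives $\Re\langle h_\varepsilon,\eta\rangle\ge0$.

On the set $\{|v|>3|g|\}$ we have $\Re(w_\varepsilon\bar v)\le-\frac23|v|^2$ and $0<|w_\varepsilon|\le\frac43|v|$, so that $\Re(h_\varepsilon\bar v)\le-\frac\lambda2|v|$. On its complement, $|h_\varepsilon\bar\eta|\le9\lambda|g|^2$. Letting $K\to\infty$ we get
\[
\int_{\{|v|>3|g|\}}|v|^2\,d\mu\le18\|g\|_2^2 .
\]
Hence $\|v\|_2^2\le27\|g\|_2^2$ and $\|w_\varepsilon\|_2\le7\|g\|_2$.

Along a sequence $\varepsilon\to0$, $w_\varepsilon$ converges weakly to some $w$, while $Aw_\varepsilon+h_\varepsilon\to f$ strongly. The graph of a maximal monotone operator is closed under this convergence, so $f\in Aw+\partial\Phi(w)$. Finally, Lemma \ref{kato} with $j(z)=\lambda|z|$ gives $\Re\langle Aw,h\rangle\ge0$, which is the last assertion.
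\end{proof}

For every $\lambda>0$ we fix one such pair $(w_\lambda,h_\lambda)$ and define
\[
\Omega_\lambda=\Omega_\lambda(f)=\{w_\lambda\ne0\}.
\]
Thus $g$ agrees outside $\Omega_\lambda$ with a function $v$ such that $|Av|\le\lambda$. The following lemma says that, up to constants, no smaller set has this property, even if an error in $L^1(X)$ is allowed.

\begin{lem}\label{minimal}
Let $f\in\ran A$. Suppose that $f=f_1+Aw_1$, where $f_1\in L^1(X)+L^2(X)$ and $w_1\in L^2(X)$ vanishes outside a set $U$. Then
\[
\mu(\Omega_\lambda)\le4\mu(U)+\frac2\lambda\int_X\Big(|f_1|-\frac\lambda2\Big)_+d\mu .
\]
\end{lem}

\begin{proof}
Let $v=w_\lambda-w_1$, so that $Av=f_1-h_\lambda$. For $\delta>0$ put $\eta=v/\max\{|v|,\delta\}$. By Lemma \ref{kato},
\[
\Re\langle h_\lambda,\eta\rangle\le\Re\langle f_1,\eta\rangle .
\]
Outside $U$ we have $v=w_\lambda$, and therefore $h_\lambda\bar\eta=\lambda|\eta|$. In particular $\eta$ is integrable there. Since $|\eta|\le1$, we obtain
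\[
\lambda\int_{X\setminus U}|\eta|\,d\mu-\lambda\mu(U)\le\frac\lambda2\int_{X\setminus U}|\eta|\,d\mu+\frac\lambda2\mu(U)+\int_X\Big(|f_1|-\frac\lambda2\Big)_+d\mu .
\]
As $\delta\to0$, $\int_{X\setminus U}|\eta|\,d\mu$ increases to $\mu(\Omega_\lambda\setminus U)$, and the result follows.
\end{proof}

The choice $w_1=0$ gives
\begin{equation}\label{trivial}
\mu(\Omega_\lambda)\le\frac2\lambda\int_X\Big(|f|-\frac\lambda2\Big)_+d\mu<\infty .
\end{equation}

We need an elementary summation lemma.

\begin{lem}\label{sum}
Let $0<r\le1$ and $r<p<2$. If $\|F_k\|_r^r\le2^{kr}m_k$ and $\|F_k\|_2^2\le4^km_k$ for every $k\in\mathbb Z$, then
\[
\Big\|\sum_k|F_k|\Big\|_p^p\le C_{p,r}\sum_k2^{kp}m_k .
\]
\end{lem}

\begin{proof}
By Chebyshev's inequality,
\[
\mu\Big(\Big\{\sum_k|F_k|>2^{j+1}\Big\}\Big)\le2^{-jr}\sum_{k>j}2^{kr}m_k+4^{-j}\Big(\sum_{k\le j}2^km_k^{1/2}\Big)^2 .
\]
Multiply by $2^{jp}$ and sum over $j$. For the last term use Young's inequality in $\ell^2(\mathbb Z)$ with the sequence $\{2^{-i(1-p/2)}\}_{i\ge0}$.
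\end{proof}

For $f\in\ran A$ and $p>0$ we put
\[
\|f\|_{(p)}^p=\sum_{k\in\mathbb Z}2^{kp}\mu(\Omega_{2^k}).
\]

\begin{prop}\label{decomp}
Let $f\in\ran A$ and $m_k=\mu(\Omega_{2^k}\cup\Omega_{2^{k+1}})$. Then $f=\sum_kb_k$ in $L^2(X)$, where $b_k=Av_k$, the function $v_k\in\Dom A$ vanishes outside a set of measure $m_k$, and
\[
\|b_k\|_\infty\le3\cdot2^k,\qquad\|b_k\|_2^2\le18\cdot4^km_k .
\]
Moreover, $\|f\|_{\HH}\le C\|f\|_{(1)}$, and every Riesz transform satisfies $\|Rf\|_p\le C_p\|f\|_{(p)}$ for $0<p<2$.
\end{prop}

\begin{proof}
Let $v_k=w_{2^k}-w_{2^{k+1}}$, so that $b_k=h_{2^{k+1}}-h_{2^k}$. The $L^\infty$ bound is clear. Lemma \ref{tails} gives $\|b_k\|_1\le6\cdot2^km_k$, and hence the $L^2$ bound.

We check that $h_\lambda\to0$ as $\lambda\to0$ and $h_\lambda\to f$ as $\lambda\to\infty$, in $L^2(X)$. By Lemma \ref{balayage}, $\|h_\lambda\|_2\le\|f\|_2$. As $\lambda\to0$, $h_\lambda\to0$ uniformly, hence weakly, and $\|h_\lambda\|_2^2\le\Re\langle f,h_\lambda\rangle\to0$. For the other limit write $f=Ag$. Then
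\[
\lambda\|w_\lambda\|_1=\Re\langle h_\lambda,w_\lambda\rangle\le\Re\langle f,w_\lambda\rangle\le7\|f\|_2\|g\|_2 .
\]
So $w_\lambda$ is bounded in $L^2(X)$ and tends to $0$ in $L^1(X)$ as $\lambda\to\infty$. Thus $w_\lambda\to0$ weakly. Since $Aw_\lambda$ is bounded, it also tends to $0$ weakly. Hence $h_\lambda\to f$ weakly, and the convergence is strong because $\|h_\lambda\|_2\le\|f\|_2$.

Each $b_k$ is $\sqrt{18}\,2^km_k$ times an atom, and this gives the bound in $\HH$. Finally, $Rb_k=\mathsf Dv_k$ vanishes outside a set of measure $m_k$ and $\|Rb_k\|_2\le\|b_k\|_2$. By H\"older's inequality, Lemma \ref{sum} applies to $F_k=|Rb_k|/\sqrt{18}$ with $r=p/2$.
\end{proof}

To pass from $\ran A$ to $\Lo$ we will use that, for $f\in\Lo$,
\begin{equation}\label{approx}
f-P_tf=A\int_0^tP_sf\,ds\in\ran A,\qquad\lim_{t\to\infty}\|P_tf\|_2=0 .
\end{equation}

\section{Proof of Theorem \ref{thm1}}

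\subsection{Proof of Theorem \ref{thm1} (i)}
All the operators in the statement are bounded on $\Lo$ with absolute constants. We first show that
\begin{equation}\label{off}
\int_{X\setminus\Omega}|T(Aw)|\,d\mu\le C\int_\Omega|Aw|\,d\mu
\end{equation}
whenever $w\in\Dom A$ vanishes outside a set $\Omega$ of finite measure. For a Riesz transform the left-hand side is zero.

Consider $T=m(L)$, with constants that may depend on $\vartheta$. Let $\gamma$ be the boundary of the sector $\{|\arg z|<(\vartheta+\pi/2)/2\}$, oriented upwards, and put
\[
\kappa(s)=\frac1{2\pi i}\int_\gamma e^{sz}z^{1/2}m(z)\,dz,\quad s>0 .
\]
Then $|\kappa(s)|\le Cs^{-3/2}$. By Fubini's theorem and Cauchy's formula, for $\xi>0$,
\[
\int_0^\infty(e^{-s\xi}-1)\kappa(s)\,ds=\frac1{2\pi i}\int_\gamma\frac{\xi z^{-1/2}m(z)}{\xi-z}\,dz=\xi^{1/2}m(\xi).
\]
The truncated integrals are bounded by $C\xi^{1/2}$. So the spectral theorem gives, for $w\in\Dom A$,
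\begin{equation}\label{mult}
m(L)Aw=\lim_{\varepsilon\to0}\int_\varepsilon^\infty(e^{-sL}w-w)\kappa(s)\,ds\quad\text{in }L^2(X).
\end{equation}
It follows that $|m(L)Aw|\le C\,\mathcal Tw$ outside $\Omega$, and Lemma \ref{tails} yields \eqref{off}.

The maximal operator and the square function correspond to the families $m_t(z)=e^{-t\sqrt z}$ and $m_t(z)=t\sqrt z\,e^{-t\sqrt z}$. As functions of $t$ they are bounded in $L^\infty(0,\infty)$ and in $L^2(dt/t)$, respectively, uniformly for $|\arg z|<3\pi/4$. The norm of $t\mapsto\kappa_t(s)$ in that space is then at most $Cs^{-3/2}$. Thus $|T(Aw)|\le C\,\mathcal Tw$ outside $\Omega$ in these cases too.

By \eqref{off} and H\"older's inequality on $\Omega$, we have $\|Ta\|_1\le C$ for every atom. To pass to infinite sums we use the weak type estimate. Let $f\in\ran A\cap L^1(X)$. By Lemma \ref{balayage} and \eqref{trivial},
\[
\|h_\lambda\|_2^2\le\lambda\|f\|_1,\qquad\lambda\mu(\Omega_\lambda)\le2\|f\|_1,\qquad\int_{\Omega_\lambda}|Aw_\lambda|\,d\mu\le3\|f\|_1 .
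\]
Since $f=h_\lambda+Aw_\lambda$, these bounds and \eqref{off} give $\lambda\mu(\{|Tf|>2\lambda\})\le C\|f\|_1$. By \eqref{approx} this extends to $\Lo\cap L^1(X)$.

Now let $f=\sum_j\lambda_ja_j$ belong to $\Lo\cap\HH$. The remainders $f-\sum_{j\le J}\lambda_ja_j$ lie in $\Lo$ and tend to $0$ in $L^1(X)$. Their images under $T$ tend to $0$ in measure. Hence $|Tf|\le\sum_j|\lambda_j||Ta_j|$ almost everywhere, and (i) follows.

\subsection{Proof of Theorem \ref{thm1} (ii)}
By \eqref{approx} we may assume that $f\in\ran A$. With the notation of Proposition \ref{decomp}, $|Tf|\le\sum_k|Tb_k|$, and
\[
\|Tb_k\|_1\le\sqrt{18}\,2^km_k,\qquad\|Tb_k\|_2^2\le18\cdot4^km_k .
\]
Lemma \ref{sum} with $r=1$ and \eqref{trivial} give
\[
\|Tf\|_q^q\le C_q\sum_k2^{k(q-1)}\int_{\{|f|>2^{k-1}\}}|f|\,d\mu\le C_q\|f\|_q^q .
\]

\section{Proof of Theorem \ref{thm2}}

In this section the constants depend on $X$ and $L$. Fix $n$ such that $\mu(tB)\le Ct^n\mu(B)$ for all balls $B$ and $t\ge1$, and an integer $K>n/4$. The Gaussian bound and $\mu(X)=\infty$ imply that $L$ is injective. We use three known facts, valid for $f\in L^2(X)$.
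\begin{enumerate}[label=(\alph*)]
\item If $S_Lf\in L^1(X)$, then $f=\sum_i\lambda_ia_i$ in $L^2(X)$, with $\sum_i|\lambda_i|\le C\|S_Lf\|_1$. Each $a=a_i$ has the form $L^Kb$, where, for some ball $B$ of radius $r$ and for $0\le k\le K$, the function $L^kb$ is supported in $B$ and $\|L^kb\|_2\le r^{2(K-k)}\mu(B)^{-1/2}$ (\cite[Chapter 4]{HLMMY}).
\item If $\varphi$ is an even Schwartz function whose Fourier transform is supported in a small enough interval about $0$, then $\varphi(tA)$ enlarges supports by a distance at most $t$ (\cite[Lemma 3.5]{HLMMY}).
\item If $\Psi$ is an even Schwartz function with $\Psi(0)=1$, then $\|S_Lf\|_1\le C\|\sup_{t>0}|\Psi(tA)f|\|_1$ (\cite{SY}).
\end{enumerate}

We first prove that $\|f\|_{\HH}\le C\|S_Lf\|_1$. Choose $\varphi$ as in (b) with $\int_0^\infty\varphi=1$. For $a=L^Kb$ as in (a), define
\[
w_0=\int_0^r\varphi(tA)a\,dt,\qquad w_j=\int_{2^{j-1}r}^{2^jr}\varphi(tA)a\,dt,\quad j\ge1 .
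\]
By the spectral theorem, $w_j\in\Dom A$, $a=\sum_{j\ge0}Aw_j$ in $L^2(X)$, and $\|Aw_0\|_2\le C\|a\|_2$. For $j\ge1$,
\[
\|Aw_j\|_2\le\int_{2^{j-1}r}^{2^jr}\|(tA)^{2K+1}\varphi(tA)b\|_2\frac{dt}{t^{2K+1}}\le C2^{-2jK}\mu(B)^{-1/2}.
\]
By (b), $w_j$ vanishes outside $2^{j+2}B$. So $Aw_j$ is $C2^{-j(2K-n/2)}$ times an atom, and $\|a\|_{\HH}\le C$. The estimate now follows from (a).

For the converse, take a rapidly decreasing function $\eta$ on $[1,\infty)$ such that $\int_1^\infty\eta=1$ and $\int_1^\infty s^k\eta(s)\,ds=0$ for all integers $k\ge1$ (\cite[Chapter III, \S1.7]{St}). Then
\[
\Psi(\xi)=\int_1^\infty\eta(s)e^{-s|\xi|}\,ds
\]
is an even Schwartz function, $\Psi(0)=1$, and $\sup_t|\Psi(tA)f|\le C\sup_t|P_tf|$. By (c) and Theorem \ref{thm1}(i), $\|S_Lf\|_1\le C\|f\|_{\HH}$ for $f\in L^2(X)\cap\HH$.

The two norms are therefore equivalent on $L^2(X)\cap\HH=L^2(X)\cap H^1_L$, which is dense in both spaces.

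\section{Proof of Theorem \ref{thm3} and Corollary \ref{cor4}}

\subsection{Preliminaries}
We write $\bar\nabla=(\nabla,\partial_y)$, $\bar\nabla_\alpha=(\nabla_\alpha,\partial_y)$ and $\bar\Delta=\Delta_\mu+\partial_y^2$. Let
\[
\mathcal W_s=\exp\left(i\int_0^s\alpha(\circ\,dx_r)-\int_0^sV(x_r)\,dr\right),
\]
where the first integral is a Stratonovich integral. Note that $0<|\mathcal W_s|\le1$. The Feynman--Kac--It\^o formula (see \cite{Gu}) states that $e^{-sL}F(x)=\E_x[\mathcal W_sF(x_s)]$. In particular (A2) holds. Since the two components of $Z$ are independent, for $z=(x,y)$ we get
\begin{equation}\label{poisson}
P_yF(x)=\E_z[\mathcal W_\tau F(x_\tau)]
\end{equation}
for functions on $M$, and
\begin{equation}\label{green}
GF(z):=\E_z\int_0^\tau\mathcal W_sF(Z_s)\,ds=\frac12\int_0^\infty\int_{|y-r|}^{y+r}P_t(F(\cdot,r))(x)\,dt\,dr
\end{equation}
for functions on $M\times(0,\infty)$. We denote by $G_0$ the operator $G$ for $\alpha=0$ and $V=0$, in which $Q_t$ replaces $P_t$. Put
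\[
[F]=\int_0^\infty\int_Mr|F(x,r)|\,d\mu(x)\,dr .
\]
Since $Q_t$ is symmetric and $Q_t1=1$,
\begin{equation}\label{mass}
\int_MG_0|F|(x,y)\,d\mu(x)=\int_0^\infty\int_M\min\{y,r\}|F(x,r)|\,d\mu(x)\,dr,
\end{equation}
and this increases to $[F]$ as $y\to\infty$. Also, under $\PP_y$ the point where $Z$ first reaches a lower level has distribution $\mu$.

Let $f\in L^2(M)$. The function $u$ is smooth and satisfies $(\partial_y^2-L)u=0$. Hence
\begin{equation}\label{gamma}
\bar\Delta|u|^2=2\Gamma,\qquad\text{where }\Gamma=|\bar\nabla_\alpha u|^2+V|u|^2 .
\end{equation}
By \eqref{poisson}, $\mathcal W_su(Z_s)$ is a martingale that converges to $\mathcal W_\tau f(x_\tau)$. Therefore $u(Z_s)\to f(x_\tau)$ almost surely as $s\uparrow\tau$. We define
\[
\mathcal S_s^2=\int_0^s\Gamma(Z_r)\,dr,\qquad\mathcal S=\mathcal S_\tau .
\]
By \eqref{gamma}, $|u(Z_s)|^2-2\mathcal S_s^2$ is a local martingale. Since $f^*<\infty$ almost surely, it follows that $\mathcal S<\infty$ almost surely. Lenglart's domination inequality (\cite[Chapter IV, Proposition 4.7]{RY}) gives $\E_z[\mathcal S^p]\le C_p\E_z[(f^*)^p]$ for $0<p<2$. Since also $|f(x_\tau)|\le f^*$, we have
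\begin{equation}\label{lenglart}
\|f\|_p^p+\sup_{y>0}\E_y[\mathcal S^p]\le C_p\|f^*\|_p^p,\quad0<p<2 .
\end{equation}

The next lemma controls the vertical projection of the set where a potential is large.

\begin{lem}\label{shadow}
Let $F\ge0$ be measurable on $M\times(0,\infty)$ and let $\beta\ge0$ be measurable on $M$. Then
\[
\mu\Big(\Big\{x:\sup_{y>0}\big(G_0F(x,y)+Q_y\beta(x)\big)>\tfrac14\Big\}\Big)\le C([F]+\|\beta\|_1).
\]
\end{lem}

\begin{proof}
Put $B=\int_0^\infty\int_0^{3r}Q_t(F(\cdot,r))\,dt\,dr$, so that $\|B\|_1=3[F]$. In \eqref{green}, the range $r\ge y/2$ contributes at most $B$, because then $y+r\le3r$.

If $r<y/2$, the variable $t$ in \eqref{green} lies in $(y/2,3y/2)$. By \eqref{mono}, $Q_t\le6Q_{y/4+s}$ on non-negative functions, for every $0<s<r/2$. Averaging in $s$ we get
\[
\frac12\int_{y-r}^{y+r}Q_t\,dt\le12\,Q_{y/4}\int_0^{r/2}Q_s\,ds .
\]
Hence $G_0F(\cdot,y)\le B+12Q_{y/4}B$. The result follows from the weak type $(1,1)$ of $\sup_yQ_y$.
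\end{proof}

\subsection{The main estimate}

\begin{prop}\label{main}
Let $f\in\ran A$ and $\lambda>0$. Then
\[
\mu(\Omega_{22\lambda}(f))\le C\mu(\{|f|>\lambda\})+C\lim_{y\to\infty}\E_y\big[1-e^{-\mathcal S^2/\lambda^2}\big].
\]
\end{prop}

\begin{proof}
\emph{Step 1: a cut-off function.} Let $W=\Gamma/\lambda^2$ and
\[
\phi(z)=\E_z\big[e^{-\mathcal S^2/\lambda^2}\big],\qquad\psi=1-\phi .
\]
By the Feynman--Kac formula and interior regularity, $\phi$ is smooth and $\bar\Delta\phi=W\phi$. The process $\phi(Z_s)e^{-\mathcal S_s^2/\lambda^2}$ is a martingale that converges to $e^{-\mathcal S^2/\lambda^2}>0$. So $\phi(Z_s)\to1$ as $s\uparrow\tau$. The identity
\[
1-e^{-\mathcal S^2/\lambda^2}=\int_0^\tau W(Z_s)\exp\Big(-\int_s^\tau W(Z_r)\,dr\Big)ds
\]
and the Markov property give $\psi=G_0(W\phi)$. By \eqref{mass}, the limit in the statement is increasing and equals
\[
m:=[W\phi].
\]
We may assume that $m<\infty$. We have $\bar\Delta\psi^2\ge2|\bar\nabla\phi|^2-2W\phi$, the function $\psi$ is bounded, and $\psi(Z_s)\to0$. It\^o's formula then yields
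\begin{equation}\label{energy}
G_0(|\bar\nabla\phi|^2)\le G_0(W\phi)=\psi .
\end{equation}

\emph{Step 2: the exceptional set.} Let $\beta=\chi_{\{|f|>\lambda\}}$ and
\[
U=\Big\{x\in M:\sup_{y>0}\big(\psi(x,y)+Q_y\beta(x)\big)>\tfrac14\Big\}.
\]
By Lemma \ref{shadow},
\begin{equation}\label{U}
\mu(U)\le C\big(m+\mu(\{|f|>\lambda\})\big).
\end{equation}
We claim that
\begin{equation}\label{good}
\phi(z)\ge\tfrac34\quad\text{and}\quad|u(z)|\le4\lambda,\qquad\text{for }z=(x,y),\ x\notin U .
\end{equation}
The first inequality is clear. For the second, note that
\[
\PP_z(|f(x_\tau)|>\lambda)\le\frac14,\qquad\PP_z(\mathcal S>\lambda)\le\frac{\psi(z)}{1-e^{-1}}<\frac25 .
\]
The martingale $N_s=\mathcal W_su(Z_s)-u(z)$ has quadratic variation at most $2\mathcal S_s^2$. Stopping it when $\mathcal S_s$ exceeds $\lambda$, we find that
\[
\PP_z(|N_\tau|>3\lambda,\ \mathcal S\le\lambda)\le\frac29 .
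\]
The three bounds add up to less than $1$. So with positive probability $|f(x_\tau)|\le\lambda$ and $|N_\tau|\le3\lambda$. Since $|u(z)|\le|f(x_\tau)|+|N_\tau|$, the claim follows.

\emph{Step 3: truncation of $u$.} Fix smooth functions $\zeta,\theta:[0,\infty)\to[0,1]$ such that $\zeta=0$ on $[0,1/2]$, $\zeta=1$ on $[3/4,\infty)$, $\theta=1$ on $[0,16]$ and $\theta=0$ on $[25,\infty)$. Define
\[
\rho=\zeta(\phi)\,\theta(|u|^2/\lambda^2),\qquad H=\rho u,\qquad H_0=\theta(|f|^2/\lambda^2)f .
\]
Then $|H|\le\min\{|u|,5\lambda\}$, $|H_0|\le\min\{|f|,5\lambda\}$, and $H(Z_s)\to H_0(x_\tau)$ as $s\uparrow\tau$. By \eqref{good}, $H(x,y)=u(x,y)$ whenever $x\notin U$. Since $(\partial_y^2-L)u=0$,
\[
\sigma:=(\partial_y^2-L)H=u\,\bar\Delta\rho+2\,\bar\nabla\rho\cdot\bar\nabla_\alpha u .
\]
On the support of $\rho$ we have $\phi\ge1/2$ and $|u|\le5\lambda$. There, by \eqref{gamma}, the function $q=|u|^2/\lambda^2$ satisfies $|\bar\nabla q|\le10W^{1/2}$ and $\bar\Delta q=2W$. Consequently,
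\[
|\bar\nabla\rho|^2+|\bar\Delta\rho|\le C(W\phi+|\bar\nabla\phi|^2).
\]
Also $|\bar\nabla_\alpha u|\le\lambda W^{1/2}$. Hence $|\sigma|\le C\lambda(W\phi+|\bar\nabla\phi|^2)$. From \eqref{energy} and \eqref{mass} we deduce that
\begin{equation}\label{sigma}
G_0|\sigma|\le C\lambda\psi,\qquad[\sigma]\le C\lambda m .
\end{equation}

By It\^o's formula, $\mathcal W_sH(Z_s)-\int_0^s\mathcal W_r\sigma(Z_r)\,dr$ is a local martingale. It is dominated by $5\lambda+\int_0^\tau|\sigma(Z_r)|\,dr$, which is integrable by \eqref{sigma}. Taking expectations at time $\tau$ gives $H=P_yH_0-G\sigma$, that is,
\begin{equation}\label{rep}
(u-H)(\cdot,y)=P_y(f-H_0)+G\sigma(\cdot,y).
\end{equation}

\emph{Step 4: the competitor.} For $T>0$ let
\[
w_1=\int_0^T(u-H)(\cdot,y)\,dy .
\]
This function belongs to $L^2(M)$ and vanishes outside $U$. By \eqref{rep} and \eqref{green},
\[
w_1=\int_0^TP_y(f-H_0)\,dy+\int_0^\infty J_r(\sigma(\cdot,r))\,dr,\qquad J_r=\frac12\int_0^T\int_{|y-r|}^{y+r}P_t\,dt\,dy .
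\]
The last integral in the formula for $w_1$ converges in $L^1(M)$, since $\|J_r\|_{1\to1}\le Tr$. By the spectral theorem,
\[
AJ_r=K_r:=\frac12\int_0^T(P_{|y-r|}-P_{y+r})\,dy .
\]
Equivalently, $(I-P_t)J_r=\int_0^tP_sK_r\,ds$ for all $t>0$, and this identity extends to $L^1(M)$ by density. If $r\le T$, most of the integral defining $K_r$ cancels:
\[
K_r=\int_0^rP_t\,dt-\frac12\int_{T-r}^{T+r}P_t\,dt .
\]
If $r>T$, then trivially $\|K_r\|_{1\to1}\le T$. In both cases $\|K_r\|_{1\to1}\le2r$. Therefore $e_T=\int_0^\infty K_r(\sigma(\cdot,r))\,dr$ satisfies
\begin{equation}\label{eT}
\|e_T\|_1\le2[\sigma]\le C\lambda m,
\end{equation}
and $Aw_1=(I-P_T)(f-H_0)+e_T$ in the sense of Section 2.

We have shown that $f=f_1+Aw_1$, with
\[
f_1=P_Tf+(I-P_T)H_0-e_T .
\]
Since $|(I-P_T)H_0|\le10\lambda$,
\[
(|f_1|-11\lambda)_+\le|e_T|+(|P_Tf|-\lambda)_+\le|e_T|+\lambda^{-1}|P_Tf|^2 .
\]
Lemma \ref{minimal} at the level $22\lambda$ gives
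\[
\mu(\Omega_{22\lambda}(f))\le4\mu(U)+\lambda^{-1}\|e_T\|_1+\lambda^{-2}\|P_Tf\|_2^2 .
\]
We conclude by using \eqref{U} and \eqref{eT} and letting $T\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Let $0<p<2$, and suppose first that $f\in\ran A$. We apply Proposition \ref{main} with $22\lambda=2^k$, multiply by $2^{kp}$ and sum over $k$. Since $p<2$,
\[
\sum_{k\in\mathbb Z}2^{kp}\min\{1,4^{-k}\mathcal S^2\}\le C_p\mathcal S^p .
\]
By monotone convergence in $y$ and \eqref{lenglart},
\begin{equation}\label{final}
\|f\|_{(p)}^p\le C_p\Big(\|f\|_p^p+\sup_{y>0}\E_y[\mathcal S^p]\Big)\le C_p\|f^*\|_p^p .
\end{equation}
The map $\mathsf D=(\nabla_\alpha,V^{1/2})$ is a gradient for $L$, because $\Dom A\subset W^{1,2}_{\rm loc}(M)$. So both assertions follow from Proposition \ref{decomp}. For $p\le1$, that proposition and \eqref{final} also give a decomposition $f=\sum_kAv_k$ with
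\[
\sum_k\|Av_k\|_\infty^p\,\mu(\{v_k\ne0\})\le C_p\|f^*\|_p^p .
\]

Now let $f\in\Lo$. By the strong Markov property, $\PP_y(f^*>\lambda)$ increases with $y$. Call its limit $\Lambda_f(\lambda)$, so that $\|f^*\|_p^p=p\int_0^\infty\lambda^{p-1}\Lambda_f(\lambda)\,d\lambda$. Stopping $Z$ at the level $T$, and using Doob's inequality for $Q_y|P_Tf|$, we obtain
\[
\Lambda_{P_Tf}(\lambda)\le\min\{\Lambda_f(\lambda),\lambda^{-2}\|P_Tf\|_2^2\}.
\]
If $\|f^*\|_p<\infty$, dominated convergence shows that $\|(P_Tf)^*\|_p\to0$ as $T\to\infty$. We apply (i) to $f-P_Tf\in\ran A$ and use Fatou's lemma to get (i) for $f$. If $p=1$, then (ii) applied to $P_Tf-P_{T'}f$ shows that $f-P_Tf$ converges in $\HH$. Its limit is $f$, by \eqref{approx}, and this proves (ii).

\subsection{Proof of Corollary \ref{cor4}}
We follow the argument of \cite{BGS}. Let $O=\{Nf>\lambda\}$, which is an open set. If $|u(z)|>\lambda$ at $z=(x,y)$, then $B_z\subset O$, and hence $Q_y\chi_O(x)\ge1/2$. Doob's inequality for the martingale $Q_{y_s}\chi_O(x_s)$ gives
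\[
\PP_y(f^*>\lambda)\le2\int_MQ_y\chi_O\,d\mu=2\mu(O).
\]
Thus $\|f^*\|_p^p\le2\|Nf\|_p^p$, and Theorem \ref{thm3} applies.

\begin{rem}\label{radial}
Theorem \ref{thm3} fails for the radial maximal function. Take $M=\mathbb R$, $d\mu=e^xdx$ and $L=-\partial_x^2-\partial_x$. Let $g(x)=e^{-x}\zeta_K(x)$, where $\zeta_K=1$ on $[1,K]$, $\zeta_K=0$ outside $[0,K+1]$, and the $C^2$ norm of $\zeta_K$ is bounded independently of $K\ge2$. Then $\|g'\|_1\ge K-1$, $\|g\|_1\le CK$ and $\|Lg\|_1\le C$. Hence $\|g-e^{-sL}g\|_1\le C\min\{K,s\}$. For $f=Ag$, formula \eqref{mult} gives
\[
\Big\|\sup_{t>0}|P_tf|\Big\|_1\le C\int_0^\infty\min\{K,s\}\frac{ds}{s^{3/2}}\le C\sqrt K,
\]
while $\|Rf\|_1\ge K-1$. Hardy spaces defined by radial maximal functions and by Riesz transforms on manifolds of exponential growth are studied in \cite{MaMV}.
\end{rem}

\end{document}
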